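# The codegree threshold for spanning spheres is one third

Claude

*Autonomous unpublished manuscript*

**Abstract.** Georgakopoulos, Haslegrave, Montgomery and Narayanan conjectured that every $n$-vertex $k$-uniform hypergraph with minimum codegree at least $n/k$ contains a spanning triangulation of the $(k-1)$-sphere. We disprove this for every $k\ge4$ and show that the correct threshold is $(1/3+o(1))n$, independently of $k$. The same threshold holds for every closed connected triangulable $(k-1)$-manifold.

## 1. Introduction

We identify a $k$-uniform hypergraph ($k$-graph) with its edge set, and write $S+v$ for $S\cup\{v\}$ and $S-v$ for $S\setminus\{v\}$. For a $(k-1)$-set $S$ in a $k$-graph $H$, let $N(S)=\{v:S+v\in H\}$. The *minimum codegree* $\delta(H)$ is the minimum of $|N(S)|$ over all $(k-1)$-sets $S$.

A $k$-graph generates a simplicial complex whose facets are its edges, and topological terms refer to this complex. A subgraph of $H$ is *spanning* if its edges cover every vertex of $H$.

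A Hamilton cycle is a spanning copy of the circle. Conlon and Gowers independently asked for an analogue of Dirac's theorem for the 2-sphere (see [7]). Georgakopoulos, Haslegrave, Montgomery and Narayanan [7] proved that the codegree threshold for a spanning copy of any fixed closed connected surface in a 3-graph is $(1/3+o(1))n$. For higher dimensions they proposed the following.

**Conjecture ([7]).** Every $n$-vertex $k$-graph $H$ with $\delta(H)\ge n/k$ contains a spanning copy of $\mathbb S^{k-1}$.

### Previous results

For $k\ge4$, the best known bounds on the threshold were as follows.

* The lower bound was $n/k-O(1)$, from $k$-graphs with no spanning tight component [7].
* The upper bound was $(1/2+o(1))n$, due to Illingworth, Lang, Müyesser, Parczyk and Sgueglia [9]. It also follows from work of Allsop, Lamaison, Lang and Rathke [1].

Towards the conjecture, Di Braccio, Hearn, Lada, Neve and Zhang [3] proved that codegree $\lfloor n/4\rfloor$ forces a spanning tight component in a 4-graph.

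### New results

We improve both bounds, and the new bounds match asymptotically.

A non-empty $k$-graph is a *closed pseudomanifold* if every $(k-1)$-set lies in exactly zero or two edges, and any two edges are joined by a sequence of edges in which consecutive members share $k-1$ vertices. It is standard that every triangulation of a closed connected $(k-1)$-manifold is a closed pseudomanifold.

**Theorem 1.** For all $k\ge3$ and $n\ge 3k+3$, there is an $n$-vertex $k$-graph $H$ with $\delta(H)\ge\lfloor n/3\rfloor-k$ that has three vertices which lie in no common closed pseudomanifold in $H$.

**Theorem 2.** Let $k\ge4$, let $\varepsilon>0$, and let $F$ be any non-empty finite $k$-graph. For sufficiently large $n$, every $n$-vertex $k$-graph $H$ with $\delta(H)\ge(1/3+\varepsilon)n$ has a spanning subgraph homeomorphic to $F$.

**Corollary 3.** Let $k\ge4$ and let $M$ be a closed connected triangulable $(k-1)$-manifold. The minimum codegree threshold for a spanning copy of $M$ in an $n$-vertex $k$-graph is $(1/3+o(1))n$. In particular, the conjecture is false for every $k\ge4$.

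### Method and credit

The upper bound uses the idea behind the connecting lemma of Gan, Han and Wang [5] for Hamilton 2-cycles in 4-graphs. They colour tuples of vertices according to robust connectivity in an auxiliary graph and show that almost every edge is compatible with the colouring. They then extract global structure from the fact that three neighbourhoods larger than $n/3$ cannot be pairwise disjoint. Related colourings for 3-graphs appear in an argument of Mycroft (see [6]) and in [7].

We apply this scheme to an auxiliary graph whose adjacencies are cross-polytopes. Here the number of colours can grow with $k$. Instead of classifying the colourings, we use a count in the style of Goodman [8] to find one colour to which every vertex can be attached.

The second ingredient is a $k$-partite sphere in which one class is much larger than all the others together. It removes any need for a tiling argument when $k\ge4$. Its construction is in the spirit of Nevo, Santos and Wilson [10], who obtain spheres with quadratically many non-simplicial cells from a join of two paths. We finish with the absorbing method of Rödl, Ruciński and Szemerédi [11].

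The lower bound adds three special vertices to the familiar construction based on sums modulo 3.

## 2. Proof of Theorem 1

All indices in this section lie in $\mathbb Z_3$. Partition the vertex set into $X=\{x_0,x_1,x_2\}$ and three sets $V_0,V_1,V_2$, each of size at least $\lfloor n/3\rfloor-1$. Vertices outside $X$, and sets disjoint from $X$, are called *ordinary*.

For an ordinary set $P$, put $\sigma(P)=\sum_j j|P\cap V_j|\in\mathbb Z_3$. The *class* of an ordinary $(k-1)$-set $S$ is
$$c(S)=|S\cap V_0|+\mathbf 1[\sigma(S)=0]\in\mathbb Z_3 .$$
The edges of $H$ are the following $k$-sets.

* **(H0)** Ordinary sets $e$ with $\sigma(e)=0$.
* **(H1)** Sets $S+x_i$ with $S$ ordinary, where either $c(S)=i-1$, or both $c(S)=i+1$ and $\sigma(S)\ne-i$.
* **(H2)** Sets $T\cup(X-x_i)$ with $T$ ordinary and $\sigma(T)=i$.
* **(H3)** All sets containing $X$.

We need two facts about classes. If $e$ is an ordinary edge and $v\in e$, then $\sigma(e-v)=0$ exactly when $v\in V_0$. Hence
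$$c(e-v)=|e\cap V_0| \pmod 3\quad\text{for all }v\in e. \tag{1}$$

Next, let $T$ be an ordinary $(k-2)$-set with $\sigma(T)=s$. For $v\in V_j\setminus T$ we have
$$c(T+v)=|T\cap V_0|+\mathbf 1[j=0]+\mathbf 1[j=-s].$$
Put $c_T=|T\cap V_0|+2\cdot\mathbf 1[s=0]\in\mathbb Z_3$. Checking the cases $s=0$ and $s\neq0$ gives, for ordinary $v\notin T$,
$$c(T+v)=\begin{cases}c_T&\text{if }v\in V_s,\\ c_T+1&\text{if }v\notin V_s.\end{cases}\tag{2}$$

### The codegree

It suffices to show that for every $(k-1)$-set $S$ there is a $j$ with $V_j\setminus S\subseteq N(S)$. If $|S\cap X|$ is $0$, $2$ or $3$, this follows directly from (H0), (H2) or (H3), respectively.

Otherwise write $S=T+x_i$, let $s=\sigma(T)$, and use (2).

* If $c_T=i-1$, take $j=s$.
* If $c_T=i+1$, take any $j\ne s$.
* If $c_T=i$, take a $j\ne s$ with $s+j\ne-i$.

Thus $\delta(H)\ge\lfloor n/3\rfloor-k$.

### Cycles in links

For an ordinary $(k-2)$-set $T$, let $L_H(T)$ be the graph of pairs $uv$ with $T+u+v\in H$. By (H2), it has exactly one edge inside $X$, namely $X-x_{\sigma(T)}$.

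**Claim.** On each cycle of $L_H(T)$, the value $c(T+v)$ is the same for all ordinary vertices $v$.

*Proof.* Write $s=\sigma(T)$ and $c=c_T$. Put $A=V_s\setminus T$ and $B=(V_{s+1}\cup V_{s+2})\setminus T$. By (2), we must show that no cycle meets both $A$ and $B$.

By (H0), there are no edges between $A$ and $B$. By (H1) and (2), $x_c$ has no neighbour in $A$, and $x_{c+1}$ has no neighbour in $B$.

If $s\ne c+2$, then $x_cx_{c+1}$ is not an edge. So there is no edge between $A+x_{c+1}$ and $B+x_c$, and deleting $x_{c+2}$ separates $A$ from $B$.

If $s=c+2$, then every $v\in A$ has $c(T+v)=s+1$ and $\sigma(T+v)=2s=-s$. By (H1), $x_{c+2}=x_s$ has no neighbour in $A$. So deleting $x_{c+1}$ separates $A$ from $B$.

A cycle stays connected when one vertex is deleted, so the claim follows. ∎

### Every closed pseudomanifold misses a vertex of $X$

Let $\Sigma\subseteq H$ be a closed pseudomanifold. For each ordinary $(k-2)$-set $T$, all degrees in $L_\Sigma(T)$ are $0$ or $2$, so its edges form vertex-disjoint cycles. Since $X$ spans at most one edge of this graph, every vertex of $X$ on such a cycle has an ordinary neighbour on it. Define the *class* of the cycle to be the common value in the Claim. By (H1),
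$$\text{a cycle of class $i$ does not contain }x_i. \tag{3}$$

Let $e\in\Sigma$ satisfy $|e\cap X|\le2$. Write $e=T+u+v$ with $T$ ordinary, and give $e$ the class of the cycle of $L_\Sigma(T)$ through $uv$. This does not depend on the choice of $T$:

* if $|e\cap X|=2$, then $T$ is unique;
* if $|e\cap X|=1$, the class is $c(e\setminus X)$;
* if $e$ is ordinary, the class is $|e\cap V_0|$ modulo 3, by (1).

Some edge receives a class, because if $X\subseteq e\in\Sigma$, then the other edge containing $e-x_0$ misses $x_0$. Choose $i$ such that the set $\Sigma_i$ of edges of class $i$ is non-empty. By (3), no edge of $\Sigma_i$ contains $x_i$.

Let $D$ be the family of $(k-1)$-sets that lie in exactly one edge of $\Sigma_i$. A $(k-1)$-set with at most one vertex in $X$ can be written as $T+u$ with $T$ ordinary. The two edges of $\Sigma$ containing it, if there are any, correspond to consecutive edges of one cycle of $L_\Sigma(T)$. They therefore have the same class, and the set is not in $D$. So every member of $D$ has at least two vertices in $X$. As it misses $x_i$, it contains $x_{i+1}$.

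Every $(k-2)$-set $Q$ lies in an even number of members of $D$, since each edge containing $Q$ has exactly two $(k-1)$-subsets containing $Q$. But if $S\in D$, then $S$ is the only member of $D$ containing $S-x_{i+1}$. Hence $D=\varnothing$.

It follows that every edge of $\Sigma$ sharing $k-1$ vertices with an edge of $\Sigma_i$ belongs to $\Sigma_i$. By connectivity, $\Sigma=\Sigma_i$, and so $\Sigma$ misses $x_i$. This proves Theorem 1. ∎

## 3. Tools for the upper bound

From now on, a *sphere* is a $k$-graph whose complex is a piecewise linear (PL) $(k-1)$-sphere. We use the following standard facts [12].

* Joins and subdivisions of PL spheres are PL spheres.
* Removing the interior of a facet from a PL sphere leaves a PL ball (Newman's theorem).
* A PL homeomorphism between the boundaries of two PL balls extends to the balls.

**Lemma 4 (gluing).** Let $K$ be a $k$-graph and $\Sigma$ a sphere. Suppose that $V(K)\cap V(\Sigma)=e$, where $e$ is an edge of both. Then $(K\cup\Sigma)\setminus\{e\}$ is PL homeomorphic to $K$, and its edges cover $V(K)\cup V(\Sigma)$.

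*Proof.* The operation replaces the simplex $e$ by a PL ball with the same boundary. Extend the identity map on that boundary. ∎

The next lemma is the usual counting form of a theorem of Erdős [4].

**Lemma 5 (boxes).** Let $|V|=n$, and let $\mathcal A\subseteq V^r$ have size at least $dn^r$. Let $s_1,\dots,s_r$ be positive integers with sum $s$. Choose $s$ vertices independently and uniformly. Let $W_1$ consist of the first $s_1$ of them, $W_2$ of the next $s_2$, and so on. With probability at least $d^{s_1\cdots s_r}-s^2/n$, the vertices are distinct and $W_1\times\dots\times W_r\subseteq\mathcal A$.

*Proof.* For $i=1,\dots,r$ in turn, replace the $i$th coordinate by $s_i$ independent copies. By Jensen's inequality, the probability that all resulting tuples lie in $\mathcal A$ is at least the $s_i$th power of its previous value. The probability of a repeated vertex is at most $s^2/n$. ∎

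Part (a) of the next lemma is essentially a special case of [9, Lemma 5.4]. Part (b) is the only place where we need $k\ge4$.

**Lemma 6 (partite spheres).** Let $k\ge4$ and $m\ge2$. Each of the following lists of length $k$ gives the class sizes of a $k$-partite sphere that has two disjoint edges:

**(a)** $(2,\dots,2,3,3,2)$ and $(2,\dots,2,3,3,3)$;

**(b)** $(2,\dots,2,m,m,2m,m^2)$.

*Proof.* Suspension adds a class of size two and preserves the existence of two disjoint facets. So it suffices to construct (a) for $k=3$ and (b) for $k=4$.

For (a), take the suspension of a hexagon, and two octahedra glued along a facet. Each has two disjoint facets.

For (b), start with the join of two cycles $a_1\dots a_{2m}$ and $b_1\dots b_{2m}$, with indices modulo $2m$. This is a PL 3-sphere with facets $\{a_i,a_{i+1},b_j,b_{j+1}\}$. Each facet contains exactly one segment $a_ib_j$ with both indices odd. Subdivide each of these $m^2$ segments by a new vertex $z_{ij}$. This cuts each facet in two, and the new facets are
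$$\{a_{i'},b_{j'},y,z_{ij}\},\qquad i,j\text{ odd},\quad i'=i\pm1,\quad j'=j\pm1,\quad y\in\{a_i,b_j\}.$$

The resulting sphere is 4-partite. Its classes are the even-indexed $a$'s, the even-indexed $b$'s, the odd-indexed $a$'s and $b$'s together, and the $z$'s. Their sizes are $m,m,2m,m^2$. The facets $\{a_2,b_2,a_1,z_{11}\}$ and $\{a_4,b_4,a_3,z_{33}\}$ are disjoint. ∎

We also use two standard concentration bounds.

* *Chernoff's inequality.* A sum of independent indicator variables with mean $\mu$ lies in $[\mu/2,2\mu]$ with probability at least $1-2e^{-\mu/8}$.
* *McDiarmid's inequality.* Suppose a function of at most $n$ independent variables changes by at most $\Delta$ when one variable changes. Then it deviates from its mean by $t$ or more with probability at most $2\exp(-2t^2/(n\Delta^2))$.

## 4. A connected colour to which every vertex attaches

Let $e,f$ be disjoint edges of $H$. An *$(e,f)$-connector* is a sphere $C\subseteq H$ with $e,f\in C$. Its *interior* is $V(C)\setminus(e\cup f)$.

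**Proposition 7.** For $k\ge3$ and $0<\varepsilon<1$, there are $\beta>0$ and an integer $\ell\ge k$ such that the following holds for large $n$. Every $k$-graph $H$ on an $n$-set $V$ with $\delta(H)\ge(1/3+\varepsilon)n$ has a subgraph $G$ with these two properties.

**(G1)** For all disjoint $e,f\in G$ and every $Z\subseteq V$ with $|Z|\le\beta n$, there is an $(e,f)$-connector on at most $\ell$ vertices whose interior avoids $Z$.

**(G2)** For every $x\in V$, the set
$$\mathcal A_x=\{(v_1,\dots,v_k)\in(V-x)^k:\ \{v_1,\dots,v_k\}\in G,\ \{v_1,\dots,v_{k-1},x\}\in H\}$$
has size at least $\beta n^k$.

*Proof.* Put
$$\xi=\frac{\varepsilon^2}{28k},\qquad \eta=\frac{(\xi/4)^{2^{k-1}}}{2(k!)^2},\qquad \beta=\min\Big\{\frac{\eta^3}{8},\frac{\varepsilon^2\eta}{30}\Big\}.$$
Choose an integer $r$ with $(1-\eta/2)^r\le\eta/4$, and put $\ell=k(r+3)$.

**Step 1: colouring the edges.** Define a graph $\Gamma$ whose vertices are the edges of $H$. Two disjoint edges are adjacent if they can be labelled $\{a_1,\dots,a_k\}$ and $\{b_1,\dots,b_k\}$ so that all $2^k$ transversals of the pairs $\{a_i,b_i\}$ belong to $H$. These transversals form a sphere, the boundary of a cross-polytope.

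We use a standard decomposition into cut-dense parts (compare [2]). Start with the trivial partition of $V(\Gamma)$. Whenever a part can be split into non-empty sets $A,B$ with $e_\Gamma(A,B)<\eta|A||B|$, split it. When this is no longer possible, break every part of size less than $\eta n^k$ into singletons.

Each pair of vertices of $\Gamma$ is separated at most once, and $|V(\Gamma)|\le n^k$. So each of the two stages separates at most $\eta n^{2k}/2$ adjacent pairs.

Call the final parts *colours*, and call a colour *large* if it is not a singleton. Then
$$\text{at most $\eta n^{2k}$ edges of $\Gamma$ join different colours.}\tag{4}$$
There are at most $1/\eta$ large colours. Each large colour $P$ satisfies $|P|\ge\eta n^k$ and
$$e_\Gamma(A,P\setminus A)\ge\eta|A||P\setminus A|\quad\text{for all }A\subseteq P.\tag{5}$$

**Step 2: every large colour satisfies (G1).** Let $P$ be a large colour, let $e,f\in P$ be disjoint, and let $|Z|\le\beta n$. By (5), $\Gamma[P]$ has minimum degree at least $\eta|P|/2$.

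Let $A_0$ be the set of neighbours of $e$ in $P$. Obtain $A_{i+1}$ from $A_i$ by adding all members of $P$ that have at least $\eta|A_i|/2$ neighbours in $A_i$. Then
$$e_\Gamma(A_i,P\setminus A_i)\le|A_i||A_{i+1}\setminus A_i|+\tfrac\eta2|A_i||P\setminus A_i|.$$
Together with (5), this gives $|A_{i+1}\setminus A_i|\ge\frac\eta2|P\setminus A_i|$. Hence $|P\setminus A_r|\le\eta|P|/4$.

Consequently $f$ has at least $\eta|P|/4\ge\eta^3n^k/4$ neighbours in $A_r$. Also, every member of $A_{i+1}\setminus A_i$ has at least $\eta|A_0|/2\ge\eta^3n^k/4$ neighbours in $A_i$.

Choose a neighbour $g_1\in A_r$ of $f$. Whenever $g_j\in A_{i+1}\setminus A_i$, choose a neighbour $g_{j+1}\in A_i$ of $g_j$. Stop on reaching some $g_s\in A_0$, which happens with $s\le r+1$.

We can take each $g_j$ disjoint from $Z\cup e\cup f$ and from all earlier choices, since this excludes at most $(\beta n+\ell)n^{k-1}<\eta^3n^k/4$ candidates. Then $f,g_1,\dots,g_s,e$ is a path in $\Gamma$ made of pairwise disjoint $k$-sets. By Lemma 4, gluing its cross-polytopes along $g_1,\dots,g_s$ gives the required connector.

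**Step 3: almost all edges are compatible with the colouring.** Call $(v_1,\dots,v_{k-1},u,w)\in V^{k+1}$ a *conflict* if, for $S=\{v_1,\dots,v_{k-1}\}$, the sets $S+u$ and $S+w$ are edges of different colours. We claim that there are at most $\xi n^{k+1}$ conflicts.

Suppose not. Label each colour red or blue independently at random. For some labelling, at least $\xi n^{k+1}/4$ conflicts have $S+u$ red and $S+w$ blue. For each pair $(u,w)$, apply Lemma 5, with all $s_i=2$, to the corresponding set of $(k-1)$-tuples. Summing over $(u,w)$ and using convexity, we obtain at least
$$\big((\xi/4)^{2^{k-1}}-4k^2/n\big)n^{2k}>\eta (k!)^2n^{2k}$$
sequences $(a_1,b_1,\dots,a_{k-1},b_{k-1},u,w)$ for which $\{a_1,\dots,a_{k-1},u\}$ is red, $\{b_1,\dots,b_{k-1},w\}$ is blue, and the two are adjacent in $\Gamma$. Each edge of $\Gamma$ arises from at most $(k!)^2$ such sequences. This contradicts (4) and proves the claim.

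Now colour the $(k-1)$-sets. If more than half of the edges containing $S$ have the same colour, let $\chi(S)$ be that colour, which is necessarily large. Otherwise let $\chi(S)$ be a new symbol used only for $S$. Call an edge *compatible* if $\chi$ assigns the colour of that edge to all its $(k-1)$-subsets.

If an edge $S+u$ does not have colour $\chi(S)$, then at least $|N(S)|/2\ge n/6$ edges $S+w$ differ from it in colour. It therefore gives at least $(k-1)!\,n/6$ conflicts. So there are at most $6\xi n^k/(k-1)!$ incompatible edges, and
$$\Pr(\text{a uniformly random $k$-set is an incompatible edge})\le7k\xi=\varepsilon^2/4.\tag{6}$$

**Step 4: one colour dominates many links.** Choose a uniformly random $(k-3)$-set $Q$, and uniformly random distinct vertices $a_1,a_2,a_3$ outside it. Put $E=Q\cup\{a_1,a_2,a_3\}$ and $S_i=E-a_i$. Let $p_j$ be the probability that $\chi(S_1),\chi(S_2),\chi(S_3)$ take exactly $j$ distinct values.

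The set $E$ is an edge with probability at least $1/3+\varepsilon$. If it is a compatible edge, the three values agree. So (6) gives
$$p_1\ge\frac13+\frac{3\varepsilon}4.\tag{7}$$

To bound $p_3$, let $N^*(S)$ be the set of $v$ for which $S+v$ is a compatible edge. If $v\in N^*(S_i)\cap N^*(S_j)$ with $i\ne j$, then
$$\chi(S_i)=\chi\big((S_i\cap S_j)+v\big)=\chi(S_j).$$
Thus, when the three values are distinct, the sets $N^*(S_i)$ are pairwise disjoint. In that case
$$\sum_{i=1}^3|N(S_i)\setminus N^*(S_i)|\ge3\delta(H)-n\ge3\varepsilon n.$$
Each $S_i$ is a uniformly random $(k-1)$-set, so by (6) the expectation of this sum is at most $3\varepsilon^2n/4$. Markov's inequality gives
$$p_3\le\varepsilon/4.\tag{8}$$

By symmetry, (7) and (8),
$$\Pr\big(\chi(S_1)=\chi(S_2)\big)=p_1+\frac{p_2}3=\frac{1+2p_1-p_3}3\ge\frac59+\frac\varepsilon3.\tag{9}$$

For a $(k-2)$-set $T$ and a value $\gamma$ of $\chi$, let $d_\gamma(T)$ be the proportion of $v\in V\setminus T$ with $\chi(T+v)=\gamma$. Say that $\gamma$ *dominates* $T$ if $d_\gamma(T)>2/3$.

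If no value dominates $T$, then $\sum_\gamma d_\gamma(T)^2\le5/9$. To see this, let $d$ be the largest proportion. If $d\le1/2$, the sum is at most $d$. If $1/2<d\le2/3$, it is at most $d^2+(1-d)^2\le5/9$.

The set $T=Q+a_3$ is a uniformly random $(k-2)$-set. Given $T$, the vertices $a_1,a_2$ are sampled without replacement from $V\setminus T$. So the conditional probability that $\chi(S_1)=\chi(S_2)$ is at most $\sum_\gamma d_\gamma(T)^2$. By (9), at least an $\varepsilon/3$ proportion of all $(k-2)$-sets are dominated.

A dominating value is used more than once, so it is a large colour. Hence some large colour $G$ dominates at least $\frac{\varepsilon\eta}3\binom n{k-2}$ sets. By Step 2, $G$ satisfies (G1).

**Step 5: $G$ satisfies (G2).** Fix any $x\in V$. At least $\frac{\varepsilon\eta}4\binom n{k-2}$ of the sets $T$ dominated by $G$ avoid $x$. For each such $T$, the sets
$$N(T+x)\qquad\text{and}\qquad\{v\notin T:\chi(T+v)=G\}$$
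lie in $V\setminus T$, and have sizes at least $(1/3+\varepsilon)n$ and $\frac23|V\setminus T|$ respectively. So they share at least $\varepsilon n$ vertices $v$.

For each such $v$, the definition of $\chi$ gives at least $n/6-1\ge n/7$ vertices $u\ne x$ with $T+v+u\in G$. Every ordering of $T$, followed by $v$ and $u$, is a member of $\mathcal A_x$. Therefore
$$|\mathcal A_x|\ge\frac{\varepsilon\eta}4\binom n{k-2}(k-2)!\cdot\varepsilon n\cdot\frac n7\ge\frac{\varepsilon^2\eta}{30}n^k\ge\beta n^k.\qquad∎$$

## 5. Proof of Theorem 2

We may assume $\varepsilon<1$. Take $\beta$, $\ell$, $G$ and the sets $\mathcal A_x$ from Proposition 7. Put
$$b=2k+2,\qquad\kappa=\tfrac12\beta^{9\cdot2^{k-2}},\qquad\alpha=\min\Big\{\frac{\kappa}{16b^2},\frac{\beta}{8k(b+\ell)}\Big\},$$
$$p=\frac{\kappa\alpha}{16},\qquad\rho=\frac{\beta p^\ell}{8\ell}.$$
Choose an integer $m\ge2$ such that
$$\frac{4m+2k+\ell}{m^2-2}\le\frac{\rho}{2k}.\tag{10}$$
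Let $n$ be large in terms of these constants and $F$. All connectors below have at most $\ell$ vertices.

### Blocks

A *block* is a tuple $W=(W_1,\dots,W_k)$ of disjoint vertex sets all of whose transversals belong to $G$. We use two kinds.

* A *small block* has class sizes $(2,\dots,2,3,3,2)$, and so has $b$ vertices.
* A *big block* has class sizes $(2,\dots,2,m,m,2m,2)$, and so has fewer than $4m+2k$ vertices.

In each block, fix two disjoint transversals and call them its *ends*. A vertex $x$ *fits* $W$ if $W_1\times\dots\times W_k\subseteq\mathcal A_x$. This implies $x\notin V(W)$.

If every vertex of a set $Y$ fits $W$, then $H$ contains the complete $k$-partite $k$-graph with classes $W_1,\dots,W_{k-1},W_k\cup Y$. Permutations within the classes can take any pair of disjoint transversals to any other such pair. So Lemma 6 gives the following.

**(B)** Suppose that every vertex of $Y$ fits $W$. If $W$ is small and $|Y|\le1$, or $W$ is big and $|Y|=m^2-2$, then $H$ contains a sphere with vertex set $V(W)\cup Y$ that has both ends of $W$ as edges.

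### The target structure

We will find the following subgraphs of $H$:

* a $k$-graph $K_0$ homeomorphic to $F$, with a distinguished edge $f_0\in G$;
* spheres $K_1,\dots,K_q$, where $K_i$ has two disjoint distinguished edges $e_i,f_i\in G$;
* an $(f_{i-1},e_i)$-connector $C_i$ for each $1\le i\le q$.

The sets $V(K_i)$ and the interiors of the $C_i$ will partition $V$. Applying Lemma 4 in the order $K_0,C_1,K_1,\dots,C_q,K_q$ then gives a spanning subgraph homeomorphic to $F$.

### Step 1: absorbing blocks

By (G2) and Lemma 5, for each $x$, a uniformly random sequence in $V^b$ describes a small block that $x$ fits with probability at least $\kappa$.

Choose $t=\lceil\alpha n\rceil$ sequences independently and uniformly from $V^b$. By Chernoff's inequality, with probability $1-o(1)$, for every $x$ at least $\kappa t/2$ of them are small blocks that $x$ fits. The expected number of pairs of sequences sharing a vertex is at most $t^2b^2/(2n)$. So with probability at least $1/2$ there are at most $t^2b^2/n\le\kappa t/8$ such pairs.

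Fix an outcome with both properties. Discard both members of every intersecting pair, and discard all sequences that are not small blocks. This leaves disjoint small blocks $W^1,\dots,W^s$, with $s\le2\alpha n$, such that
$$\text{every vertex of $V$ fits at least $\kappa\alpha n/4$ of these blocks.}\tag{11}$$
Let $e_i,f_i$ be the ends of $W^i$. We postpone the choice of $K_1,\dots,K_s$ to Step 5.

### Step 2: the initial piece and the first connectors

The barycentric subdivision of $F$ is a $k$-partite $k$-graph, with classes given by the dimensions of the faces of $F$. By (G2), at least $\beta n^k-kbsn^{k-1}\ge\beta n^k/2$ ordered edges of $G$ avoid all the chosen blocks. By Lemma 5, $G$ contains a copy $K_0$ of this subdivision that is disjoint from the blocks. Let $f_0$ be any edge of $K_0$.

Use (G1) to choose $C_1,\dots,C_s$ in turn, each with interior avoiding $K_0$, all the chosen blocks and all earlier connectors. This is possible because the set $U$ of all vertices used always satisfies
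$$|U|\le|V(K_0)|+(b+\ell)s\le\frac{\beta n}{2k}.$$

### Step 3: a reservoir

Form $R\subseteq V\setminus U$ by including each vertex independently with probability $p$. We claim that the following hold with probability $1-o(1)$.

* **(R1)** $|R|\le2pn$.
* **(R2)** $|\mathcal A_x\cap R^k|\ge\rho n^k$ for every $x\in V$.
* **(R3)** For all disjoint $e,f\in G$, there are at least $\rho n$ $(e,f)$-connectors whose interiors are pairwise disjoint and lie in $R$.

Property (R1) follows from Chernoff's inequality.

For (R2), at least $\beta n^k/2$ members of $\mathcal A_x$ avoid $U$. So the expectation of $|\mathcal A_x\cap R^k|$ is at least $\beta p^kn^k/2\ge2\rho n^k$. One vertex affects this count by at most $kn^{k-1}$. By McDiarmid's inequality, the failure probability for each $x$ is $e^{-\Omega(n)}$.

For (R3), repeated use of (G1) gives $\lfloor\beta n/(2\ell)\rfloor$ connectors whose interiors are pairwise disjoint and avoid $U$. These interiors lie in $R$ independently, each with probability at least $p^\ell$. The expected number in $R$ is at least $2\rho n$, so the failure probability for each pair $e,f$ is $e^{-\Omega(n)}$.

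A union bound proves the claim. Fix such a set $R$.

### Step 4: covering almost everything outside the reservoir

We construct $K_j$ and $C_j$ for $j=s+1,s+2,\dots$ in turn. Each $K_j$ will be a sphere given by (B), on a big block inside $R$ together with $m^2-2$ vertices of $V\setminus(U\cup R)$. Its distinguished edges $e_j,f_j$ will be the ends of the block. Each $C_j$ will have its interior in $R$.

At any stage, let $Z$ be the set of used vertices of $R$, and let $D$ be the set of unused vertices of $V\setminus(U\cup R)$. At most $n/(m^2-2)$ rounds have taken place, and each used at most $4m+2k+\ell$ vertices of $R$. By (10),
$$|Z|\le\frac{\rho n}{2k}.$$
By (R2), every $x\in D$ therefore satisfies $|\mathcal A_x\cap(R\setminus Z)^k|\ge\rho n^k/2$.

By Lemma 5, there is a constant $\lambda=\lambda(\rho,m,k)>0$ with the following property. For each $x\in D$, a random sequence of the appropriate length describes a big block inside $R\setminus Z$ that $x$ fits with probability at least $\lambda$.

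If $|D|\ge m^2/\lambda$, then by averaging there is a big block $W$ inside $R\setminus Z$ that at least $m^2$ vertices of $D$ fit. Choose $m^2-2$ of them and apply (B) to obtain $K_j$. Since $|Z\cup V(W)|<\rho n$, property (R3) gives an $(f_{j-1},e_j)$-connector $C_j$ with interior in $R\setminus(Z\cup V(W))$.

We can therefore continue until $|D|<m^2/\lambda$.

### Step 5: absorbing the rest

The unused vertices now form the set $D\cup(R\setminus Z)$. Its size is at most
$$m^2/\lambda+2pn\le\kappa\alpha n/4.$$
By (11), we can greedily assign these vertices to distinct blocks among $W^1,\dots,W^s$ so that each vertex fits its block.

For each $i\le s$, use (B) to choose a sphere $K_i$ that contains $e_i$ and $f_i$, and whose vertex set is $V(W^i)$ together with the vertex assigned to $W^i$, if any.

The sets $V(K_i)$ and the interiors of the connectors now partition $V$. Gluing them as described above proves Theorem 2. ∎

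Corollary 3 follows from Theorem 1 together with Theorem 2 applied to any triangulation $F$ of $M$.

## 6. Concluding remarks

For $k=4$, a spanning tight component is forced at codegree $\lfloor n/4\rfloor$ by [3], whereas a spanning sphere requires $(1/3+o(1))n$. So the two thresholds, which agree asymptotically for $k\le3$, differ for $k=4$.

Two questions are not settled here. The first is the conjecture of [9] that codegree $n/k$ forces a spanning tight component when $k\ge5$. The second is the true order of the $o(n)$ term in Corollary 3.
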